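\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lara}[1]{\langle #1\rangle}
\newcommand{\inte}{\operatorname{int}}
\newenvironment{pr}{\begin{proof}[\textbf{Proof:}]}{\end{proof}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newenvironment{ithm}[2]{\par\medskip\noindent\textbf{Theorem~\ref{#1}} (#2)\textbf{.}\ \itshape}{\par\medskip}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\title{Convex timelike surfaces and the theorems of Alexandrov and Pogorelov in Lorentzian signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

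\begin{abstract}
We prove the Lorentzian counterparts of Alexandrov's realization theorem and of Pogorelov's rigidity theorem. A Lorentzian surface has timelike curvature bounded below by zero, in the sense of triangle comparison, if and only if it is locally isometric to a convex timelike surface in three-dimensional Minkowski space. Globally, every such space that is a sphere with an initial point, a final point and finite total curvature is isometric to the surface of a convex body. The body is unique up to a Poincar\'e transformation. No regularity is assumed on either side.
\medskip

\noindent\emph{MSC2020:} 53C23, 53C45, 53C50, 53B30, 51K10, 52A15
\end{abstract}

\tableofcontents

\section{Introduction}

Synthetic curvature bounds entered geometry through convex surfaces. Alexandrov \cite{Ale48} showed that the length metrics of non-negative curvature on the sphere are exactly those induced on boundaries of convex bodies in Euclidean space. Pogorelov \cite{Pog73} showed that the metric determines the body. These two theorems say what the triangle comparison axiom describes, and neither assumes any smoothness.
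\medskip

In Lorentzian signature, triangle comparison goes back to Harris \cite{Har82} and was made into an axiom for Lorentzian pre-length spaces by Kunzinger and S\"amann \cite{KS18}. The axiom is by now well understood. It can be expressed through hyperbolic angles and their monotonicity \cite{BS23,BMS22} and in several other ways \cite{BKR24}. It agrees with the smooth notion \cite{BKOR}, it globalizes \cite{BHNR}, it yields a splitting theorem \cite{BORS23}, and it forces maximizers to have a causal character \cite{BHS26}. Much less is known about which spaces satisfy it. The non-smooth examples come mainly from products and cones \cite{AGKS23,Ket26}, and Beran and S\"amann \cite{BS23} list the construction of coordinates among the directions for further work. Here we determine the two-dimensional spaces of non-negative timelike curvature. They turn out to be the convex timelike surfaces.

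Realization problems in Lorentzian space forms have a large literature, see e.g.\ \cite{Fil07,FS17,Pro25}. Almost all of it concerns \emph{spacelike} surfaces, whose intrinsic geometry is that of a metric space. The closest earlier work is by Schlenker \cite{Sch01}, who characterized the metrics induced on compact convex \emph{polyhedra} in Minkowski space. We claim no novelty for the polyhedral case, although we include a proof adapted to our purpose. We are not aware of earlier realization or rigidity theorems for general convex timelike surfaces.

\subsection{Main results and outline of the article}

A \emph{convex timelike surface} is an open part of the boundary of a convex set with interior in $\R^3_1$ at which all supporting planes are timelike. Its time separation is the supremum of the lengths of causal curves in the surface. The local result is the following.

\begin{ithm}{thm-local}{Local characterization}
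A Lorentzian surface has non-negative timelike curvature if and only if it is locally isometric to a convex timelike surface in $\R^3_1$.
\end{ithm}

The global results concern closed two-dimensional universes. A \emph{spindle} (Definition \ref{def-spindle}) is a Lorentzian sphere of non-negative timelike curvature and finite total curvature, with a big bang $p$ and a big crunch $q$. A \emph{convex spindle} (Definition \ref{def-convex}) is a compact convex set $K\subseteq\R^3_1$ with two tips $p\ll q$ at which the tangent cones are strictly timelike. As in Alexandrov's theorem, $K$ may be planar, and then its surface $S_K$ is doubly covered. For example, $-dt^2+a(t)^2d\theta^2$ is a spindle if $a$ is concave, Lipschitz and vanishes at both ends, and it is realized by a surface of revolution. In general the curvature of a spindle can be any non-zero finite measure.

The surface of every convex spindle is a spindle (Theorem \ref{thm-convex}). Our two main theorems show that this correspondence is a bijection.

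\begin{ithm}{thm-real}{Realization}
Every spindle is isometric to the surface of a convex spindle in $\R^3_1$.
\end{ithm}

\begin{ithm}{thm-rig}{Rigidity}
Every isometry between the surfaces of two convex spindles is induced by a Poincar\'e transformation of $\R^3_1$.
\end{ithm}

The article is organized as follows. Subsections \ref{subsec-not} and \ref{subsec-cur} fix the setting. In Section \ref{sec-null} we pass from triangle comparison to a metric $-e^\vp du\,dv$ whose curvature is a measure. This plays the role of Reshetnyak's isothermal coordinates \cite{Res93}. Section \ref{sec-convex} develops the intrinsic geometry of convex timelike surfaces.

Section \ref{sec-rig} proves rigidity. The main point is a maximum principle: for two isometric convex spindles, the difference of the Minkowski distances from the initial tips cannot have a positive maximum. To prove it without regularity we add the two surfaces, an idea that goes back to Pogorelov's mixing of isometric surfaces \cite{Pog73}, and compare two Monge--Amp\`ere measures. In Section \ref{sec-real} we realize polyhedral spindles by Alexandrov's continuity method \cite{Ale05} and pass to the limit.

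\subsection{Notation and conventions}\label{subsec-not}

Points of $\R^3_1$ are written $(T,w)$ with $w\in\R^2$, and $\lara{\cdot,\cdot}=-dT^2+|dw|^2$. Poincar\'e transformations preserve the time orientation and may reverse the orientation. On $\R^2_1$ we use null coordinates $(u,v)$, with metric $-du\,dv$. In either space $\tau_0$ denotes the time separation. For $y,z\in\R^2$ we write $y\le z$ or $y<z$ if the inequality holds for both coordinates. The letters $c,C$ denote positive constants where no confusion can arise, and $a\asymp b$ means $cb\le a\le Cb$.

For Lorentzian pre-length spaces we refer to \cite{KS18,BS23}. Only the topology and the time separation $\tau$ will matter. Accordingly, as in \cite{BHS26}, a \emph{timelike curve} is a continuous curve that is strictly increasing for $\ll$. A \emph{realizer} is a timelike curve along which $\tau$ is additive. An \emph{isometry} is a homeomorphism that preserves $\tau$.

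\subsection{Curvature comparison for Lorentzian surfaces}\label{subsec-cur}

\begin{defi}[Lorentzian surface]
A \emph{Lorentzian surface} is a strongly causal Lorentzian pre-length space $X$ that is a topological $2$-manifold, and in which every neighborhood of a point $x$ meets $I^+(x)$ and $I^-(x)$. It has \emph{non-negative timelike curvature} if it is covered by open sets $U$, called \emph{comparison neighborhoods}, with the following properties.
\begin{enumerate}
\item $\tau$ is finite and continuous on $U\times U$.
\item Any $y\ll z$ in $U$ are joined by a realizer in $U$.
\item If $y,z$ lie on the sides of a timelike triangle in $U$, and $\bar y,\bar z$ are the corresponding points on a comparison triangle in $\R^2_1$, then $\tau(y,z)\le\tau_0(\bar y,\bar z)$.
\end{enumerate}
\end{defi}

This is timelike curvature bounded below by $0$ in the sense of \cite{KS18}. For a smooth surface it means that timelike geodesics focus. In such a space the timelike diamonds form a basis of the topology. Triangle comparison will be used through the following lemma, whose second part is a form of the angle monotonicity of \cite{BS23}.

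\begin{lem}[Convexity and monotonicity]\label{lem-comp}
In a comparison neighborhood the following hold.
\begin{enumerate}
\item Let $\gamma$ be a realizer parametrized by $\tau$-arclength and let $y$ be a point. Then $\tau(\gamma(t),y)^2+\tau(y,\gamma(t))^2-t^2$ satisfies the three-point convexity inequality on the set of $t$ for which $\gamma(t)$ and $y$ are timelike related.
\item Let $y,z$ be timelike related to $x$, and join them to $x$ by realizers. Let $y_\lambda,z_\lambda$ be the points on these realizers at the fraction $\lambda\in(0,1]$ of their lengths from $x$. Then $\tau(y_\lambda,z_\lambda)\le\lambda\tau(y,z)$.
\end{enumerate}
\end{lem}
\begin{pr}
For (i), note that the corresponding function in a comparison triangle is affine. For (ii), if $y_\mu\ll z_\mu$, then comparison in the triangle with vertices $x,y_\mu,z_\mu$ gives $\tau(y_\lambda,z_\lambda)/\lambda\le\tau(y_\mu,z_\mu)/\mu$ for $\lambda\le\mu$. So this continuous quotient, once positive, does not decrease up to $\lambda=1$.
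\end{pr}

\section{Null coordinates and the curvature measure}\label{sec-null}

In the first two subsections $X$ is a Lorentzian surface of non-negative timelike curvature.

\subsection{Null coordinates}

\begin{pop}[Null charts]\label{pop-chart}
Every point of $X$ lies in a timelike diamond that is homeomorphic to an open rectangle of $\R^2$ in such a way that $y\ll z$ if and only if $y<z$.
\end{pop}
\begin{pr}
Let $\sigma$ be a timelike curve with $\sigma(0)=x$ in a comparison neighborhood. By the Schoenflies theorem, $x$ is interior to a small closed disc that $\sigma$ cuts into two closed half-discs $B_\pm$. Choose $\eps$ so that $D=I(\sigma(-\eps),\sigma(\eps))$ lies in this disc. For $y\in D$ define the radar times
\[
a(y)=\sup\{t:\sigma(t)\ll y\},\qquad b(y)=\inf\{t:y\ll\sigma(t)\}.
\]
They are continuous, by the continuity of $\tau$ and the reverse triangle inequality. We have $a\le b$, and by strong causality equality holds exactly on $\sigma$. So the map $\Psi$ given by $(a,b)$ on $B_+$ and by $(b,a)$ on $B_-$ is continuous on $D$.

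Let $y\ll z$. Then $\tau(\sigma(a(y)),z)\ge\tau(y,z)>0$, so $a(y)<a(z)$, and likewise $b(y)<b(z)$. Hence $\Psi(y)<\Psi(z)$ if $y,z$ lie in the same half-disc. Otherwise we split a realizer from $y$ to $z$ at a point of $\sigma$ and get the same conclusion.

Conversely, let $\Psi(y)<\Psi(z)$. If $b(y)<a(z)$, then $y\ll z$. This covers the case of different half-discs. In the remaining case choose
\[
r<a(y)<s<a(z)\le b(y)<t<b(z)<t'.
\]
Take timelike curves from $\sigma(r)$ through $y$ to $\sigma(t)$, and from $\sigma(s)$ through $z$ to $\sigma(t')$. After replacing initial and final pieces by segments of $\sigma$, they stay in the half-disc of $y$ and $z$. Their endpoints interlace, so they meet. The meeting point comes after $y$ on the first curve, since $s>a(y)$. It comes before $z$ on the second, since $t<b(z)$. Thus $y\ll z$.

By strong causality $\Psi$ is injective, so it is a chart by invariance of domain. It remains to restrict to a small rectangle.
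\end{pr}

We call such charts \emph{null charts} and their coordinate lines \emph{null lines}. Up to exchanging $u$ and $v$, transition maps have the form $(\alpha(u),\beta(v))$ with $\alpha,\beta$ increasing. A realizer between two points of a null chart is an increasing graph. After reparametrizing $u$ and $v$, the diamond between its endpoints becomes $Q=(0,L)^2$, and the realizer becomes $\gamma(t)=(t,t)$, parametrized by $\tau$-arclength. We call this chart \emph{adapted to $\gamma$}.

\subsection{The conformal factor}

Fix an adapted chart. For intervals $I=[a,a']$ and $J=[b,b']$ in $(0,L)$ put
\[
A(I,J)=\tau\big((a,b),(a',b')\big)^2,\qquad B(I,J)=\log\frac{A(I,J)}{|I||J|}.
\]

\begin{lem}[One corner on the realizer]\label{lem-corner}
If $I,J$ lie in a fixed compact interval and share their left or their right endpoint, then $0\le B(I,J)\le C\max(|I|,|J|)$.
\end{lem}
\begin{pr}
Let $y=(u,v)$, say with $u<v$. By Lemma \ref{lem-comp}(i) the function
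\[
P(t)=\tau(\gamma(t),y)^2+\tau(y,\gamma(t))^2-(t-u)(t-v)
\]
is convex on $[0,u]\cup[v,L]$. It vanishes at $u$ and $v$, so $P\ge0$. The reverse triangle inequality gives
\[
\sqrt{uv+P(0)}+\sqrt{(L-u)(L-v)+P(L)}\le L .
\]
With $P(0),P(L)$ replaced by $0$, the left-hand side is at least $L-C(v-u)^2$. Hence $P(0),P(L)\le C(v-u)^2$. For $t\le u$ convexity yields
\[
P(t)\le C(u-t)(v-u)^2\le C(v-u)\,(u-t)(v-t),
\]
and the case $t\ge v$ is symmetric.
\end{pr}

\begin{lem}[Blow-up along a realizer]\label{lem-blow}
Let $x=\gamma(t)$ with $0<t<L$. As $r\to0$, the functions $\tau_r(y,z)=\tau(x+ry,x+rz)/r$ converge to $\tau_0$ locally uniformly.
\end{lem}
\begin{pr}
By Lemma \ref{lem-corner} this holds if $y$ or $z$ is on the diagonal. By monotonicity it suffices to prove pointwise convergence for $y<z$ on a line that meets the diagonal, at $o$ say. If $o$ is between $y$ and $z$, every realizer from $y$ to $z$ crosses the diagonal, and the claim follows. By symmetry we may assume $o<y$. Then $\tau_r(y,z)\le\tau_r(o,z)-\tau_r(o,y)$, and the right-hand side tends to $\tau_0(y,z)$. So $\limsup\tau_r\le\tau_0$ in all cases, locally uniformly.

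It follows that the $\tau_r$-realizers from $o$ to $z$ converge to the straight segment. Choose points $y_r$ on them converging to a point $y'$ of the segment just after $y$. Then $\tau_r(y,z)\ge\tau_r(o,z)-\tau_r(o,y_r)$, and the right-hand side tends to $\tau_0(y',z)$.
\end{pr}

We write $I<I'$ if $\max I\le\min I'$. The next lemma is the form that the curvature bound takes in null coordinates.

\begin{lem}[Four-rectangle inequality]\label{lem-four}
If $I<I'$ and $J<J'$, then $A(I,J)A(I',J')\le A(I,J')A(I',J)$.
\end{lem}
\begin{pr}
Inserting the gaps and multiplying, we reduce to the case where the four rectangles have a common corner $x$. By continuity we may assume that $x$ is an interior point of some realizer $\gamma'$. Near $x$ we use the chart adapted to $\gamma'$, centered at $x$.

Let $y$ be timelike related to $x$ and define $y_\lambda$ as in Lemma \ref{lem-comp}(ii). Apply that lemma to $y$ and a point of $\gamma'$ on the other side of $x$. Together with Lemma \ref{lem-corner}, it shows that $y_\lambda/\lambda$ stays bounded. So for finitely many points $y$ we may choose limits $\bar y$ of $y_\lambda/\lambda$ along a common sequence $\lambda\to0$. By Lemmas \ref{lem-comp}(ii) and \ref{lem-blow},
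\begin{equation}\label{eq-log}
\tau_0(0,\bar y)=\tau(x,y),\qquad \tau_0(\bar y,0)=\tau(y,x),\qquad \tau_0(\bar y,\bar z)\le\tau(y,z).
\end{equation}

Let $y$ be the bottom corner of $I\times J$ and $z$ the top corner of $I'\times J'$. Write $\bar y=(-y_1,-y_2)$ and $\bar z=(z_1,z_2)$. Then $A(I,J)=y_1y_2$ and $A(I',J')=z_1z_2$.

Choose $y'\ll x$ with the same $u$-coordinate as $y$, close to the bottom corner of $I\times J'$. Then $\tau(y',x)<\tau(y,x)$, so $y'_\lambda\ne y_\lambda$. By Lemma \ref{lem-comp}(ii) these two points are never timelike related. By continuity in $\lambda$, the $u$-coordinate of $y'_\lambda$ therefore remains at most that of $y_\lambda$. So the first coordinate of $\bar y'$ is at most $-y_1$.

In the same way choose $z'\gg x$ with the same $v$-coordinate as $z$, close to the top corner of $I\times J'$. The second coordinate of $\bar z'$ is at least $z_2$. By \eqref{eq-log} we get $\tau(y',z')^2\ge y_1z_2$, hence $A(I,J')\ge y_1z_2$. Symmetrically $A(I',J)\ge z_1y_2$. Now multiply.
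\end{pr}

For a locally bounded Borel function $\vp$, define the length of a non-decreasing Lipschitz curve $(u(s),v(s))$ as $\int e^{\vp/2}\sqrt{\dot u\dot v}\,ds$. Let $\tau_\vp$ be the supremum of such lengths. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-strip}
\text{the part of a curve where $u\in E$ has length at most } e^{\sup\vp/2}\sqrt{|E|\,\Delta v},
\end{equation}
and likewise for $v$. In particular $\tau_\vp$ is continuous, and it does not depend on the values of $\vp$ on a null set of null lines.

\begin{thm}[Conformal form of the metric]\label{thm-conf}
In an adapted chart $\tau=\tau_\vp$, where
\begin{equation}\label{eq-phi}
\vp(u,v)=F(u)+G(v)-\omega\big((u_0,u]\times(v_0,v]\big).
\end{equation}
Here $F,G$ are locally bounded, $\omega\ge0$ is a Radon measure, and the rectangle is counted with the sign of $(u-u_0)(v-v_0)$.
\end{thm}
\begin{pr}
Let all intervals lie in a compact interval $\Lambda$, and fix $J_0<\Lambda<J_1$. The quantity
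\[
\Delta(I,I';J,J')=B(I,J')+B(I',J)-B(I,J)-B(I',J')
\]
is additive in each pair of arguments. By Lemma \ref{lem-four} it is non-negative for $I<I'$ and $J<J'$. So $b(I)=B(I,J_0)-B(I,J_1)$ is monotone, and $0\le\Delta(I,I';J_0,J)\le b(I')-b(I)$ for $I<I'$. If $I$ and $I'$ are arbitrary intervals between $I_-$ and $I_+$, it follows that
\[
|\Delta(I,I';J,J')|\le2\big(b(I_+)-b(I_-)\big).
\]
Thus $\Delta$ is bounded. Moreover, for all but countably many $u$ we have $\Delta\to0$ as $I,I'\to u$, uniformly in $J,J'$. The same holds with the variables exchanged. Call a number \emph{good} if it has both properties.

Let $I,J\to u$ with $u$ good. Extend $I$ and $J$ to the right, to intervals $I^*,J^*\to u$ with a common right endpoint. Up to errors that tend to $0$, Lemma \ref{lem-corner} gives
\begin{align*}
B(I,J)-B(I^*,J)&\approx B(I,I^*)-B(I^*,I^*)\approx0,\\
B(I^*,J)-B(I^*,J^*)&\approx B(J^*,J)-B(J^*,J^*)\approx0,
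\end{align*}
and $B(I^*,J^*)\approx0$. So $B(I,J)\to0$. The same computation with bounded errors shows that $B$ is bounded on $\Lambda$.

Consequently $B(I,J)-B(I',J)\approx B(I,I)-B(I',I)\to0$ as $I,I'\to u$, uniformly in $J$. The same holds in the second variable. Hence for good $u,v$ the limit
\[
\vp(u,v)=\lim_{I\to u,\ J\to v}B(I,J)
\]
exists. By Lemma \ref{lem-four} its mixed increments over rectangles are non-positive, so it has the form \eqref{eq-phi}.

Finally, take a non-decreasing curve parametrized by $u+v$, and a partition of it with rectangles $I_k\times J_k$. Then $\sum_k A(I_k,J_k)^{1/2}$ is at most the time separation of the endpoints, with equality for realizers. As the mesh tends to $0$, these sums converge to the $\vp$-length, by Lebesgue's differentiation theorem and dominated convergence.
\end{pr}

\begin{rem}[The curvature measure]\label{rem-omega}
For any $\vp$ of the form \eqref{eq-phi}, the time separation $\tau_\vp$ determines $\vp$. Indeed, $A(I,J)$ equals $\int_Ie^F\int_Je^G$ times the exponential of a number between the extreme values of the last term of \eqref{eq-phi} on $I\times J$. So $B(I,J)\to\vp(u,v)$ as $I,J$ shrink to $u,v$, for $u$ and $v$ outside a null set.

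It follows that a transition map $(\alpha,\beta)$ between two such charts is locally bi-Lipschitz and changes $\vp$ by $\log\dot\alpha+\log\dot\beta$. Therefore $\omega=-\partial_u\partial_v\vp$ is a well-defined measure on $X$. We call it the \emph{curvature measure}. For a smooth metric it is the absolute value of the Gauss curvature times the area element.

Passing to the coordinates $\int e^F$ and $\int e^G$, we can achieve $F=G=0$ in a chart centered at a given point. This \emph{normal chart} is unique up to isometries of $\R^2_1$.
\end{rem}

\subsection{Spindles}

\begin{defi}[Spindle]\label{def-spindle}
A \emph{spindle} is a Lorentzian pre-length space $X$, homeomorphic to the $2$-sphere, with two points $p,q$ such that the following hold.
\begin{enumerate}
\item $\tau$ is finite and continuous, and timelike related points are joined by realizers.
\item $p\ll x\ll q$ for all $x\in X^\circ=X\setminus\{p,q\}$.
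\item $X^\circ$ is a Lorentzian surface of non-negative timelike curvature with $\omega(X^\circ)<\infty$.
\end{enumerate}
\end{defi}

We now write all spindles down. Let $\mathcal Z=\R^2/\Z(1,-1)$, with the time function $t=u+v$. Let $\omega$ be a finite measure on $\mathcal Z$ and $\tilde\omega$ its lift to $\R^2$. Let $F,G$ be locally bounded, with $F(\cdot+1)=F+\kappa$ and $G(\cdot+1)=G+\kappa$ for some $\kappa\in\R$. Put
\begin{equation}\label{eq-model}
\vp(u,v)=F(u)+G(v)-\tilde\omega\big(\{z\le(u,v),\ t(z)>0\}\cup\{z>(u,v),\ t(z)\le0\}\big).
\end{equation}
This is a function on $\mathcal Z$, and locally it has the form \eqref{eq-phi}. A point at time $t'$ between $0$ and $t$ has $|t-t'|$ lifts in the set in \eqref{eq-model}, up to an error of at most one. Hence $\vp$ differs by a bounded amount from a concave function of $t$. The slopes of this function at $-\infty$ and $+\infty$ are $\ell_-$ and $-\ell_+$, where
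\[
\ell_-=\kappa+\omega\{t\le0\},\qquad \ell_+=\omega\{t>0\}-\kappa .
\]
If $\ell_\pm>0$, we call $\vp$ a \emph{model}. Then $\vp\le C-c|t|$. We let $X_\vp=\mathcal Z\cup\{p,q\}$ be the compactification by the two ends, and extend $\tau_\vp$ to $p$ and $q$ by taking suprema.

We say that models $\vp_j$ \emph{converge} to $\vp$ if the following conditions hold. They are locally uniformly bounded and satisfy $\vp_j\le C-c|t|$ uniformly. Moreover, for each $R$ there are sets $E_j\subseteq\R/\Z$ with $|E_j|\to0$ such that
\[
\sup\{|\vp_j-\vp|:\ |t|\le R,\ u,v\notin E_j\}\to0 .
\]
By \eqref{eq-strip}, $\tau_{\vp_j}\to\tau_\vp$ uniformly in this case. We use the same notion of convergence on rectangles.

\begin{pop}[Spindles are models]\label{pop-model}
Every spindle is isometric to $X_\vp$ for a model $\vp$.
\end{pop}
\begin{pr}
The cylinder $X^\circ$ is orientable, so its null lines form two transverse foliations. Take a probability measure $\mu$ of full support and put $\theta(x)=\int(\tau(y,x)-\tau(x,y))\,d\mu(y)$. This function is continuous on $X$ and strictly increasing along null lines. A null line that accumulated at a point of $X^\circ$ would cross a chart infinitely often, gaining a fixed amount of $\theta$ each time. So every null line runs from $p$ to $q$.

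Consequently a level set $\Sigma\subseteq X^\circ$ of $\theta$ meets each null line exactly once. It is a compact $1$-manifold and a retract of $X^\circ$, hence a circle. In the universal cover, the two projections to the lift of $\Sigma$ give coordinates $u,v$. They are null coordinates near each point, and we can normalize the deck transformation to be $(1,-1)$. Along a null line the non-constant coordinate is strictly increasing. So $X^\circ$ is identified with an open subset of $\mathcal Z$.

Suppose $t$ is bounded above along some null line, with supremum $M$. For every $x\in X^\circ$, each null line eventually enters the neighborhood $I^+(x)$ of $q$. Hence $t\le M$ on $X^\circ$. Choose $x$ with $t(x)>M-\frac12$. The null line $u=u(x)+\frac12$ can only enter $I^+(x)$ at points with $t>M$, a contradiction. The same argument applies to the past, so $X^\circ=\mathcal Z$.

Any two adapted charts along a null line are linked by a chain of overlapping ones. By Remark \ref{rem-omega} we can therefore reparametrize $u$ and $v$ periodically so that they are locally bi-Lipschitz equivalent to all adapted coordinates. Theorem \ref{thm-conf} then gives $\tau=\tau_\vp$ with $\partial_u\partial_v\vp=-\tilde\omega$, so $\vp$ has the form \eqref{eq-model}. If $\ell_-\le0$ or $\ell_+\le0$, the curve $u=v$ has infinite length, which is impossible. Finally, $\tau=\tau_\vp$ at $p$ and $q$ by continuity.
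\end{pr}

\section{Convex timelike surfaces}\label{sec-convex}

\begin{defi}[Convex spindle]\label{def-convex}
Let $C\subseteq\R^3_1$ be closed and convex. If $\dim C=3$, its \emph{surface} $S_C$ is $\partial C$. If $\dim C=2$, then $S_C$ consists of two copies of $C$, the \emph{sheets}, glued along the relative boundary, the \emph{rim}. The supremum of the lengths of future directed causal curves in $S_C$ is denoted by $\tau_C$.

A \emph{convex spindle} is a compact convex set $K$ with $\dim K\ge2$ that, after a Poincar\'e transformation, contains $p=(0,0)$ and $q=(H,0)$ and satisfies
\[
|w|\le\beta\min(T,H-T)\quad\text{on $K$, for some $\beta<1$.}
\]
We assume this normalization unless stated otherwise, and write $S_K^\circ=S_K\setminus\{p,q\}$.
\end{defi}

\begin{lem}[Elementary bounds]\label{lem-elem}
Let $K$ be a convex spindle.
\begin{enumerate}
\item Every outer conormal $a\,dT+n\cdot dw$ at a point of $S_K^\circ$ satisfies $|a|\le\beta|n|$. So the supporting planes are uniformly timelike.
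\item $\sqrt{1-\beta^2}\,T(y)\le\tau_K(p,y)\le T(y)$, and symmetrically at $q$.
\item Let $\eps>0$. For convex $C$ close enough to $K$, the Euclidean lengths of non-contractible loops in $S_C\cap\{\eps\le T\le H-\eps\}$ have a uniform positive lower bound.
\end{enumerate}
\end{lem}
\begin{pr}
For (i), evaluate the conormal at $p$ and at $q$. For (ii), the section of $K$ by a plane through $p,q,y$ provides a curve in $S_K$ from $p$ through $y$ to $q$ with $|dw/dT|\le\beta$. For (iii), $C$ contains a triangle close to a fixed triangle with vertices $p$, $q$ and a third point of $K$. The section by its plane is bounded by two curves that cross the slab at a definite distance from each other. The loop meets both.
\end{pr}

\subsection{Convergence of the time separation}

An \emph{exterior curve} of $C$ is a causal curve in $(\R^3_1\setminus C)\cup S_C$, the completion of $\R^3_1\setminus C$ in its inner Euclidean metric. The following is a Lorentzian version of the Busemann--Feller lemma.

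\begin{lem}[Exterior curves]\label{lem-ext}
An exterior curve from $y\in S_C$ to $z\in S_C$ has length at most $\tau_C(y,z)$.
\end{lem}
\begin{pr}
By compactness and the upper semicontinuity of length there is a longest such curve. A component of it outside $C$ would be a straight segment with endpoints in $C$, which is absurd.
\end{pr}

Let $C_j\to C$ locally in the Hausdorff sense. For $y_j\in S_{C_j}$ and $y\in S_C$, we write $y_j\to y$ if the points converge in $\R^3_1$ and, in case $y$ is interior to a sheet, the outer normals converge as well. Bounded sequences have convergent subsequences.

\begin{lem}[Convergence]\label{lem-conv}
Let $C_j\to C$, where $\dim C=3$ or $C$ is a planar convex spindle. Let $y_j\to y$ and $z_j\to z$. Suppose that the relative interior of $C$ contains points $o_1\ll y$ and $o_2\gg z$. Then $\tau_{C_j}(y_j,z_j)\to\tau_C(y,z)$.
\end{lem}
\begin{pr}
Causal curves in $S_{C_j}$ subconverge to causal curves, and length is upper semicontinuous. In the planar case the limit meets the rim if $y,z$ are on different sheets, so it lifts to $S_C$. This gives $\limsup\tau_{C_j}(y_j,z_j)\le\tau_C(y,z)$.

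For the converse, let $\sigma$ be a Lipschitz causal curve of positive length in $S_C$ from $y$ to $z$. Suppose first that $\dim C=3$. On some set of parameters of positive measure, $\dot\sigma$ is uniformly timelike. Let $o(s)$ move along the segment from $o_1$ to $o_2$, at constant speed on this set and at speed zero elsewhere. For small $\delta>0$ the curve
\[
\sigma_\delta=\sigma+\delta(\sigma-o)
\]
is causal and disjoint from $C$. Its length tends to that of $\sigma$ as $\delta\to0$.

If $C$ is planar, first replace $\sigma$ by a broken line with at most one corner, on the rim. This does not shorten it. Moving the corner slightly along the rim, we make both segments timelike. Now add $\delta^2d(s)\,n$ to $\sigma_\delta$, where $n$ is normal to the plane and $d(s)$ is the distance of $\sigma(s)$ to the rim, signed according to the sheet. Again we get a causal curve disjoint from $C$.

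For large $j$ this curve is disjoint from $C_j$. We join $y_j$ to its initial point by an exterior curve of $C_j$. If $y$ is interior to a sheet, the straight segment will do, since it is on the outer side of a supporting plane at $y_j$. Otherwise choose $o_{1,j}\in C_j$ converging to $o_1$, go straight to $y_j+\frac\delta2(y_j-o_{1,j})$, and from there straight to $\sigma_\delta(0)$. Treat the other end in the same way and apply Lemma \ref{lem-ext}.
\end{pr}

For a convex spindle the hypothesis holds at all $y,z\in S_K^\circ$. So $\tau_K$ is continuous on $S_K^\circ$. The Euclidean length of a causal curve is at most $\sqrt2\,\Delta T$, so $S_K^\circ$ is a Lorentzian surface.

\begin{rem}[Limits of isometries]\label{rem-lim}
We shall use the following standard argument, cf.\ \cite{MS24}. Let $Y_j\to Y$ and $Y'_j\to Y'$ be convergent sequences of models or of convex surfaces, with the tips removed. Let $\Phi_j\colon Y_j\to Y_j'$ be isometries such that $\Phi_j$ and $\Phi_j^{-1}$ preserve the precompactness of sequences. Then a subsequence converges locally uniformly to an isometry $Y\to Y'$.

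Indeed, choose sequences converging to the points of countable dense subsets of $Y$ and $Y'$, and pass to a subsequence along which their images converge. A point is determined by its time separations from a dense set. So $\Phi_j(y_j)$ converges whenever $y_j$ does, and conversely. The resulting bijection preserves $\tau$, and it is a homeomorphism by strong causality.
\end{rem}

\subsection{The curvature of a convex surface}

In this subsection $K$ is a convex spindle and $C_j\supseteq K$ are smooth convex bodies converging to $K$. In a slab $\{\eps<T<H-\eps\}$ and for large $j$, the boundary $\partial C_j$ is a uniformly timelike, globally hyperbolic cylinder. Let $N$ be its outer unit normal, which takes values in the de Sitter quadric $\{\lara{N,N}=1\}$. Let $h\ge0$ be its second fundamental form. By the Gauss equation, the cylinder has non-negative timelike curvature, and its curvature measure is the area of the normal image.

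\begin{pop}[Curvature bound]\label{pop-cbb}
$S_K^\circ$ is a comparison neighborhood.
\end{pop}
\begin{pr}
In a smooth globally hyperbolic spacetime of non-negative timelike curvature, triangle comparison holds globally; see \cite{Har82}, or \cite{BKOR} combined with \cite{BHNR}. Let $\lambda\to0$ in Lemma \ref{lem-comp}(ii). We obtain the following property of the smooth cylinders:
\begin{quote}
$(*)$ For every point $x$ and finitely many points $y$ timelike related to $x$, there are vectors $\bar y\in\R^2_1$ satisfying \eqref{eq-log}.
\end{quote}
We may assume that both past and future points occur. After a boost, \eqref{eq-log} then bounds the vectors. So $(*)$ passes to $S_K^\circ$ by Lemma \ref{lem-conv}.

Longest causal curves in $S_K$ exist. We claim that those of positive length have no null pieces, cf.\ \cite{BHS26}. Otherwise, up to time reversal, there are successive distinct points $a,x,b\in S_K^\circ$ on such a curve with $\tau_K(a,x)=0$ and $\tau_K(a,b)=\tau_K(x,b)>0$. Choose $y\ll x$ with $T(y)>T(a)$. Apply $(*)$ at $x$ to $y$, $b$ and points $a_k\ll a$ that converge to $a$. In the limit we get a past causal vector $\bar a$ with $\tau_0(\bar y,\bar a)=0$, so $\bar a\ne0$. Hence $\tau_K(a,b)\ge\tau_0(\bar a,\bar b)>\tau_K(x,b)$, a contradiction.

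By \cite[Prop.\ 3.3]{BKR24}, it suffices to verify triangle comparison for a vertex $y$ and a point $x$ of the opposite side $[a,b]$. We may assume that $x$ is interior to this side and timelike related to $y$. Apply $(*)$ at $x$. Since $\tau_0(\bar a,\bar b)\le\tau_K(a,x)+\tau_K(x,b)$, the points $\bar a,0,\bar b$ are collinear. The function $-\lara{\bar y-\cdot\,,\bar y-\cdot}$ on this line is a quadratic polynomial in arclength with leading coefficient one. Its values at $\bar a$ and $\bar b$ are at most the corresponding values in the comparison triangle. So the same is true at $0$. The points corresponding to $x$ and $y$ are in the same order as $x$ and $y$, by the reverse triangle inequality. This is the required inequality.
\end{pr}

\begin{pop}[Null charts on convex surfaces]\label{pop-bv}
\leavevmode
\begin{enumerate}
\item The curvature measure of a Borel set in $S_K^\circ$ is the area of its normal image in the de Sitter quadric. In particular, the atoms of $\omega$ are the points at which the tangent cone of $K$ contains no line.
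\item Let $\dim K=3$ and let $f\colon Q\to\partial K$ be a small normal chart. Then $f$ is bi-Lipschitz, $Df\in BV$, and $f$ induces the metric $-e^\vp du\,dv$ almost everywhere.
\item In the situation of \emph{(ii)}, let $\hat e\in\R^3_1$, and suppose that $|\lara{N,\hat e}|<\eta$ for all outer unit normals $N$ over a closed subsquare. Then on almost every $u$-line of this subsquare the essential oscillation of $e^{-\vp}\lara{\partial_uf,\hat e}$ is at most $C\eta$. The same holds for $v$-lines.
\end{enumerate}
\end{pop}
\begin{pr}
Let $x\in S_K^\circ$. Take null coordinates $f_j$ on $\partial C_j$ with $f_j(0)\to x$. We normalize them so that the two axes are affinely parametrized and $\partial_uT=\partial_vT=1$ at $0$. Then $\vp_j$ has the form \eqref{eq-phi} with $F$ and $G$ constant. By Lemma \ref{lem-elem}(i) the normal image has bounded area, so $\vp_j$ is bounded.

Let $k$ be an affinely parametrized future null geodesic in $\partial C_j$ and let $o\in C_j$. Then
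\begin{equation}\label{eq-geo}
\ddot k=-h(\dot k,\dot k)N,\qquad \frac{d}{ds}\lara{k-o,\dot k}=-h(\dot k,\dot k)\lara{k-o,N}\le0 .
\end{equation}
Near $x$, both $-\lara{k-p,\dot k}$ and $\lara{k-q,\dot k}$ are comparable to $\dot T$. The first increases and the second decreases. So $\dot T$ varies by a bounded factor. Now $e^{-\vp_j}\partial_uf_j$ is an affine tangent of the $u$-lines, and $2\lara{\partial_uf_j,\partial_vf_j}=-e^{\vp_j}$. It follows that $\partial_uT\asymp1$ and $\partial_vT\asymp1$ on a square $Q$ of fixed size.

Null coordinates are injective on the universal cover of a globally hyperbolic cylinder. By Lemma \ref{lem-elem}(iii) we can therefore choose $Q$ so small that $f_j$ is an embedding with causally convex image.

The functions $\vp_j$ are monotone in each variable on each quadrant. So a subsequence converges to a function $\vp$ of the form \eqref{eq-phi}, with $F$ and $G$ of bounded variation, and the measures $\omega_j$ converge weakly to $\omega$. We may also assume $f_j\to f$ uniformly. By Lemma \ref{lem-conv}, $f$ is an isometry from $(Q,\tau_\vp)$ onto a neighborhood of $x$. By Remark \ref{rem-omega}, $\omega$ is the curvature measure. The area of the normal image is weakly continuous under Hausdorff convergence, because support measures are \cite[Thm.\ 4.2.1]{Sch14}. This proves (i).

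If $\dim K=3$, the maps $f_j$ are uniformly bi-Lipschitz. Choosing $o\in\inte K$ in \eqref{eq-geo}, we get $\int h_{uu}\,du\le C$ on each $u$-line, and similarly $\int h_{vv}\,dv\le C$. We have
\[
\partial_u(e^{-\vp_j}\partial_uf_j)=-e^{-\vp_j}h_{uu}N,\qquad\partial_u\partial_vf_j=-h_{uv}N,\qquad 2|h_{uv}|\le h_{uu}+h_{vv}.
\]
Hence $Df_j$ is bounded in $BV$ and converges in $L^1$, and (ii) and (iii) hold for $f$. They are preserved under the change to normal coordinates, since $F$ and $G$ have bounded variation.
\end{pr}

\begin{thm}[Convex surfaces are spindles]\label{thm-convex}
The surface of a convex spindle is a spindle. Every convex timelike surface has non-negative timelike curvature.
\end{thm}
\begin{pr}
For the first claim only the continuity of $\tau_K$ at the tips remains to be shown. Let $\beta<\beta'<1$ and consider the timelike cone $\Gamma=\{|w|=\beta'T\}$. At $y\in S_K^\circ$ take an outer conormal with $|n|=1$. By Lemma \ref{lem-elem}(i) the null rays $y+s(\pm1,n)$ are exterior. Both meet $\Gamma$ at a height comparable to $T(y)$. On $\Gamma$, two points whose heights differ by a large enough fixed factor are joined by a causal spiral. So there is $C$ such that an exterior curve leads from $y$ to $z$ whenever $T(z)\ge CT(y)$. By Lemma \ref{lem-ext},
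\[
\tau_K(p,\cdot)-CT(y)\le\tau_K(y,\cdot)\le\tau_K(p,\cdot).
\]
The same argument applies at $q$.

Now let $x$ be a point of a convex timelike surface in $\partial C$. There are interior points $p\ll x\ll q$ of $C$, for otherwise separation would give a supporting plane at $x$ that is not timelike. Intersect $C$ with strictly timelike cones at $p$ and $q$ whose interiors contain $x$ and the opposite tip. The result is a convex spindle that agrees with $C$ near $x$. Small diamonds around $x$ are therefore comparison neighborhoods.
\end{pr}

\section{Rigidity}\label{sec-rig}

Let $X$ be a spindle and let $f_i\colon X\to S_{K_i}$, $i=1,2$, be isometries onto the surfaces of convex spindles. In the first two subsections both $K_i$ are three-dimensional.

\subsection{Tangent cones}

Let $x\in X\setminus\{p\}$, and let $C_i$ be the tangent cone of $K_i$ at $f_i(x)$. Rescale the isometry $f_2\circ f_1^{-1}$ around $f_i(x)$. By Lemma \ref{lem-conv} and Remark \ref{rem-lim}, every sequence of scales has a subsequence along which we obtain an isometry $\partial C_1\to\partial C_2$ that fixes the vertex. We call it a \emph{blow-up} at $x$. The necessary precompactness comes from Proposition \ref{pop-bv}(ii) if $x\neq q$, and from Lemma \ref{lem-elem}(ii) if $x=q$.

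The boundary of such a cone \emph{unfolds}, sector by sector, onto $\R^2_1$. To see this, take a Lipschitz cross-section $\sigma$ and a curve $\bar\sigma$ in $\R^2_1$ such that $(\bar\sigma,\dot{\bar\sigma})$ and $(\sigma,\dot\sigma)$ have the same Gram matrix. By Remark \ref{rem-omega} a blow-up is linear in the unfoldings. We use it to identify the two boundaries, and write $g$ for the common flat metric.

Let $e_i$ be a future unit timelike vector with $-e_i\in\inte C_i$, and let $T_i=-\lara{e_i,\cdot}$ be the \emph{height} on $\partial C_i$. The projection to $e_i^\perp$ maps $\partial C_i$ homeomorphically and induces the Riemannian metric $g+dT_i^2$. We note two facts.
\begin{itemize}
\item $T_i$ is convex in the unfolding. For smooth cones its Hessian is a positive multiple of the second fundamental form, and the general case follows by approximating the cross-section.
\item If $T_i$ is linear on a sector, then the sector is planar. Indeed, $g+dT_i^2$ is then constant, so the projection is linear too.
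\end{itemize}

\begin{lem}[Comparison of cones]\label{lem-cone}
If $C_1$ contains no line and $T_1\le T_2$, then $T_1=T_2$.
\end{lem}
\begin{pr}
Let $T$ be a Lipschitz function on the cone, homogeneous of degree one, whose gradient $\zeta$ is timelike of length greater than one. Then $g+dT^2$ is a Riemannian cone metric. Let $y(\theta)$ be a closed cross-section that is smooth in the unfolding, and regard $T$ as a function of $\theta$. The total angle of the metric is
\[
\Theta(T)=\oint\mathcal L(\theta,T,\dot T)\,d\theta,\qquad
\mathcal L=\frac{\sqrt{-g(\zeta,\zeta)-1}\ |\det_g(y,\dot y)|}{g(y,y)+T^2}.
\]
We have $\Theta(T_1)=\Theta(T_2)=2\pi$. For fixed $\theta$ and $T$, the gradient $\zeta$ is affine in $\dot T$. The reverse Cauchy--Schwarz inequality then gives $\mathcal L_{\dot T\dot T}<0$.

Linear functions are extremals of $\mathcal L$. Indeed, if $T$ is linear on a sector, choose Euclidean coordinates $w$ for $g+dT^2$, so that $T=\xi\cdot w$. Let $\eta$ be homogeneous and supported in the sector. To first order, replacing $T$ by $T+\eps\eta$ has the same effect on the metric as the change of variables $w\mapsto w+\eps\eta\xi$. The latter preserves the total angle.

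Now let $T_s=(2-s)T_1+(s-1)T_2$ for $s\in[1,2]$, and $\eta=T_2-T_1\ge0$. The gradients of the $T_s$ stay in a compact subset of the admissible range, because the set of vectors of length greater than one in a time cone is convex. Since $T_s$ is convex, $\ddot T_s$ exceeds the second derivative of the linear function with the same $1$-jet by a measure $\mu_s\ge0$, which is affine in $s$. Integration by parts and the chain rule for functions of bounded variation give
\[
\frac{d}{ds}\Theta(T_s)=\oint\eta\,\big(\mathcal L_T\,d\theta-d\mathcal L_{\dot T}\big)\ge c\oint\eta\,d\mu_s .
\]
So $\eta$ vanishes on the support of $\mu_1+\mu_2$. This support is non-empty, since $\partial C_1$ is not a plane. Each complementary sector is planar in $\partial C_1$, hence smaller than a half-plane. On it $\eta$ is linear and vanishes on both boundary rays. Thus $\eta=0$.
\end{pr}

\subsection{A maximum principle}

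\begin{pop}[Maximum principle]\label{pop-max}
Let $x\in X^\circ$ with $\omega(\{x\})=0$. Let $o_i\in\inte K_i$ with $o_i\ll f_i(x)$, and put $\rho_i=\tau_0(o_i,f_i(\cdot))$. If $\rho_1(x)>\rho_2(x)$, then $\rho_1-\rho_2$ does not have a local maximum at $x$.
\end{pop}
\begin{pr}
Suppose it does. Move each $K_i$ so that $o_i=0$ and $f_i(x)=(\rho_i(x),0)$, and write $f_i=(T_i,w_i)$. Near $f_i(x)$ the surface is the graph of a concave function of $w$. Let $\xi_i$ be its gradient at $w_i$. Then $|\xi_i|$ lies in a compact subset of $(1,\infty)$, and the outer unit normal is
\[
N_i=-(1,\xi_i)/\nu_i,\qquad\nu_i=\sqrt{|\xi_i|^2-1}.
\]
We work in a normal chart $y=(u,v)$ centered at $x$, with metric $g=-e^\vp du\,dv$. Since $x$ is not an atom, $\vp(y)\to0$ as $y\to0$, and the tangent cones are wedges or half-spaces. So the blow-ups $f_i^0=(T_i^0,w_i^0)$ of $f_i$ at $x$ are isometric maps on $\R^2_1$ that are linear on each side of some line. Put
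\[
m=w_1+w_2,\qquad Z=T_1+T_2,\qquad W=T_1-T_2 .
\]

\emph{Step 1: $W$ has a strict local maximum at $x$.} Expanding $\rho_i=(T_i^2-|w_i|^2)^{1/2}$ gives
\begin{equation}\label{eq-W}
W(y)-W(0)\le\frac{|w_1(y)|^2}{2\rho_1(x)}-\frac{|w_2(y)|^2}{2\rho_2(x)}+O(|y|^3).
\end{equation}
Suppose $W(y_k)\ge W(0)$ for some $y_k\to0$, $y_k\ne0$. Blow up at the scales $|y_k|$, with $y_k/|y_k|\to y_\infty$. The vectors $f_i^0(y_\infty)$ have the same Minkowski square and, by \eqref{eq-W}, the same $T$-component. So $|w_1^0(y_\infty)|=|w_2^0(y_\infty)|>0$. Then the right-hand side of \eqref{eq-W} is negative at $y_k$ for large $k$, a contradiction.
\medskip

\emph{Step 2: alignment of the two surfaces.} Fix a blow-up, along scales $r_k$. By \eqref{eq-W}, $T_1^0\le T_2^0$. Let $e\neq0$ span the line along which $f_2^0$ is bent; take any $e\ne0$ if $f_2^0$ is linear. By convexity
\[
0\le T_1^0(e)+T_1^0(-e)\le T_2^0(e)+T_2^0(-e)=0 .
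\]
Hence $T_1^0(e)=T_2^0(e)$, and $f_1^0$ is also linear on each side of $\R e$. After rescaling $e$ and applying an orthogonal map of the $w$-plane to each $K_i$, we may assume that
\[
f_1^0(e)=f_2^0(e)=\hat e=(a,1,0)
\]
and that $w_1,w_2$ preserve the orientation.

From now on we work on the square $Q_k$ of size $r_k$ centered at $x$, and $o(1)$ refers to $k\to\infty$. All normals at $f_i(x)$ are orthogonal to $\hat e$, so $\lara{N_i,\hat e}=o(1)$ on $Q_k$. By Proposition \ref{pop-bv}(iii), $\lara{\partial_uf_i,\hat e}$ has oscillation $o(1)$ along the $u$-lines. Its mean along these lines converges uniformly to $\lara{\partial_uf_i^0,\hat e}$, which is the constant $g_0(\partial_u,e)$, where $g_0=-du\,dv$. The same holds for $v$. Thus $\hat e-Df_i(e)$ is almost orthogonal to the tangent plane and to $N_i$. That is,
\begin{equation}\label{eq-align}
Df_i(e)=\hat e+o(1),\qquad\xi_i=(a+o(1),s_i)\qquad\text{uniformly a.e.\ on $Q_k$,}
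\end{equation}
which defines $s_i$.
\medskip

\emph{Step 3: the sum of the two surfaces.} Complete $e$ to a positive basis $(e,e^*)$. The area element of the graph is $\nu_i\,dw$, and both maps $f_i$ induce $g$. So the second component of $Dw_i(e^*)$ is $c/\nu_i+o(1)$, with the same constant $c>0$ for $i=1,2$. In the basis $(e,e^*)$ the matrices $Dm$ are therefore close to a compact convex set of triangular matrices with positive diagonal. Hence $m$ is bi-Lipschitz on $Q_k$.

Let $\zeta=DZ\,(Dm)^{-1}$ be the gradient of $Z$ as a function of $m$. Up to errors $o(1)$ we have
\[
\zeta=\big(a,\chi(s_1,s_2)\big),\qquad\chi=\frac{s_1\nu_2+s_2\nu_1}{\nu_1+\nu_2},\qquad\nu_i^2=s_i^2+a^2-1 .
\]
Put $P=a^2-1+s_1s_2+\nu_1\nu_2$. If $a^2>1$, then clearly $P>0$. If $a^2\le1$, then $e$ is not timelike, and the sign of $s_i$ is that of $\det(e,\partial_u+\partial_v)$. This is because the tangent vector $(|\xi_i|^2,\xi_i)$ is future timelike and $w_i$ preserves the orientation. So $s_1s_2>1-a^2$, and again $P>0$. By compactness $P\ge c$. A direct computation gives, up to $o(1)$,
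\begin{equation}\label{eq-pos}
\zeta\cdot\xi_1-1=\frac{\nu_1P}{\nu_1+\nu_2}\ge c,\qquad
\frac{\partial\chi}{\partial s_1}=\frac{\nu_2P}{\nu_1(\nu_1+\nu_2)^2}\ge c,
\end{equation}
and the same with the indices exchanged.
\medskip

\emph{Step 4: $Z\pm\eps W$ are concave functions of $m$ for small $\eps$.} We use the chain and product rules for bounded $BV$ functions \cite[Sec.\ 3.10]{AFP00}. Let $\psi$ be Lipschitz with $D\psi\in BV$, and let $\zeta_\psi=D\psi\,(Dm)^{-1}$. The cofactor matrix of $Dm$ is divergence free. So the derivative of $\zeta_\psi\circ m^{-1}$ is the push-forward under $m$ of $D\zeta_\psi\,(Dm)^{-1}\det Dm$, where on the jump set only the tangential derivative of $m$ enters. Hence $\psi\circ m^{-1}$ is locally concave if and only if the following two quantities are non-positive:
\begin{itemize}
\item $\mathcal D(\psi)$, the diffuse (absolutely continuous and Cantor) part of the matrix measure $D^2\psi-\zeta_\psi\cdot D^2m$;
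\item $\mathcal J(\psi)=\partial_n\psi^+-\zeta_\psi^-\cdot\partial_nm^+$, at almost every point of the jump set of $(Df_1,Df_2)$. Here $n$ is the Euclidean unit normal pointing to the side $+$.
\end{itemize}
Both are linear in $\psi$. The same criterion applies with $w_i$ in place of $m$. As $T_i$ is a concave function of $w_i$, the diffuse part $h_i$ of $-\lara{N_i,D^2f_i}$ is non-negative, and $\lambda_i=\lara{N_i^-,\partial_nf_i^+}\le0$. Note that $|\lambda_i|\asymp|\xi_i^+-\xi_i^-|$.

For $\psi=Z$ or $\psi=W$, consider the covectors $\Lambda_1=dT-\zeta_\psi\cdot dw$ and $\Lambda_2=\pm dT-\zeta_\psi\cdot dw$, with the sign $+$ for $Z$ and $-$ for $W$. They are bounded and satisfy
\begin{equation}\label{eq-ann}
\Lambda_1\circ Df_1+\Lambda_2\circ Df_2=0 .
\end{equation}
For $\psi=Z$ we have $\Lambda_i(N_i)=(\zeta\cdot\xi_i-1)/\nu_i\ge c$ by \eqref{eq-pos}.

\emph{Diffuse part.} Differentiate $\lara{Df_i,Df_i}=g$. The Koszul formula shows that the diffuse parts of $D^2f_1$ and $D^2f_2$ have the same tangential components with respect to the frames $Df_1$ and $Df_2$. By \eqref{eq-ann} these cancel, and so $\mathcal D(\psi)=-\Lambda_1(N_1)h_1-\Lambda_2(N_2)h_2$. Therefore
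\[
\mathcal D(Z)\le-c(h_1+h_2),\qquad\pm\mathcal D(W)\le C(h_1+h_2).
\]

\emph{Jump part.} Put $\lambda=|\lambda_1|+|\lambda_2|$. We claim that
\begin{equation}\label{eq-jump}
\mathcal J(Z)\le-c\lambda,\qquad|\mathcal J(W)|\le C\lambda .
\end{equation}
Let $e'$ be the unit tangent of the jump set, with $(e',n)$ positive. Write $\partial_nf_i^+=Df_i^-(b_i)+\lambda_iN_i^-$. The derivative along $e'$ does not jump, and on each side $f_1$ and $f_2$ induce the same metric. So
\[
g^-(b_1-b_2,e')=0,\qquad g^-(b_1-b_2,b_1+b_2)=\lambda_2^2-\lambda_1^2 .
\]
Since $w_i$ preserves the orientation, $\det(e',b_i)\ge c-C\lambda$. For small $\lambda$ we thus get $b_1-b_2=O(\lambda^2)$, and \eqref{eq-ann} gives
\[
\mathcal J(\psi)=\lambda_1\Lambda_1^-(N_1^-)+\lambda_2\Lambda_2^-(N_2^-)+O(\lambda^2).
\]
This proves \eqref{eq-jump} for $\lambda\le\lambda_0$, where $\lambda_0>0$ is independent of $k$.

Now let $\lambda>\lambda_0$. The bound for $W$ is then trivial. The jump of $\xi_i$ is orthogonal to $Dw_i(e')$, and by \eqref{eq-align} its first component is $o(1)$. So for large $k$ the direction of $e'$ is close to that of $e$, after exchanging the two sides if necessary. By concavity $s_i^+\le s_i^-+o(1)$ for both $i$, and one of the $s_i$ drops by at least $c\lambda_0$. By \eqref{eq-pos}, $\chi$ drops by at least $c\lambda_0$ as well. This proves \eqref{eq-jump}.

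Fix a large $k$. The bounds on $\mathcal D$ and $\mathcal J$ show that, for small $\eps>0$, both $Z+\eps W$ and $Z-\eps W$ are concave functions of $m$ on a disc around $m(x)$.
\medskip

\emph{Step 5: conclusion.} Put $V=w_1-w_2$. The isometry condition reads $dm\cdot dV=dZ\,dW$. In the coordinates $m$ it becomes
\[
\operatorname{sym}\nabla V=\operatorname{sym}(\nabla Z\otimes\nabla W)\quad\text{a.e.}
\]
For a symmetric matrix field $M$ let $\mathcal RM=\partial_{22}M_{11}-2\partial_{12}M_{12}+\partial_{11}M_{22}$. This operator annihilates symmetric gradients. For a concave function $\psi$, the distribution $-\frac12\mathcal R(\nabla\psi\otimes\nabla\psi)$ is the Monge--Amp\`ere measure of $\psi$. For smooth $\psi$ this is the classical very weak form of the Hessian determinant \cite{Iwa01}, and the general case follows by mollification.

Hence $Z+\eps W$ and $Z-\eps W$ have the same Monge--Amp\`ere measure. By the comparison principle \cite[Thm.\ 2.10]{Fig17}, the difference of two such concave functions attains its maximum over a closed disc on the boundary. This difference is $2\eps W$, in contradiction to Step 1.
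\end{pr}

\subsection{Proof of rigidity}

\begin{thm}[Rigidity]\label{thm-rig}
Every isometry between the surfaces of two convex spindles is induced by a Poincar\'e transformation of $\R^3_1$.
\end{thm}
\begin{pr}
First let both $K_i$ be three-dimensional, with $f_i(p)=0$. Put $\rho_i=\tau_0(0,f_i(\cdot))$. We claim that $\rho_1=\rho_2$.

Otherwise, say, $\rho_1-\rho_2$ has a positive maximum $M$. For $o_i\in\inte K_i$ close to $0$, consider
\[
\tau_0(o_1,f_1(\cdot))-\tau_0(o_2,f_2(\cdot))\quad\text{on the compact set }\{\rho_1-\rho_2\ge M/2\}.
\]
This function has a positive maximum at an interior point $x\ne p$. By Proposition \ref{pop-max}, $x$ belongs to the countable set that consists of $q$ and the atoms of $\omega$.

Fix $o_2$, and fix one blow-up at each point of this countable set. At the maximum point $x$, let $e_i$ be the unit vector in the direction $f_i(x)-o_i$. The corresponding heights on the tangent cones satisfy $T_1\le T_2$, so $T_1=T_2$ by Lemma \ref{lem-cone}. Since $\partial C_1$ spans $\R^3_1$, this determines $e_1$ in terms of $x$. So $o_1$ lies on one of countably many lines. As $o_1$ ranges over an open set, this is a contradiction, and the claim follows.

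Let $\Omega_i$ be the convex domain of the hyperbolic plane formed by the directions from $0$ into $\inte K_i$. We have $\rho_i(x)=\tau(p,x)$ exactly if the segment from $0$ to $f_i(x)$ lies in $\partial K_i$. So $f_i/\rho_i$ maps the set $U=\{\rho_i>\tau(p,\cdot)\}$, which does not depend on $i$, homeomorphically onto $\Omega_i$. Away from $q$ this map is locally bi-Lipschitz, and it induces the metric $(g+d\rho_i^2)/\rho_i^2$ almost everywhere. Hence $\Omega_1$ and $\Omega_2$ are isometric, and there is a Lorentz transformation $A$ with $f_2=A\circ f_1$ on $U$. Every other point lies on a realizer from $p$ to a point of $\overline U$ that both $f_i$ map to a straight segment. So $f_2=A\circ f_1$ on $X$.

Next suppose that $K_2$ is planar and $K_1$ is not. Let $\iota$ be the isometry of $X$ that exchanges the sheets. By the first case, $f_1\circ\iota=A\circ f_1$. Here $A$ fixes the tips and reverses the orientation, so it is a reflection in a plane. This plane cuts $\partial K_1$ into two open caps, which are the images of the open sheets. The normal image of a cap has positive area, whereas $\omega$ vanishes on the sheets. This contradicts Proposition \ref{pop-bv}(i).

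Finally let both $K_i$ be planar, in the same plane. Then $\tau(p,\cdot)$ and $\tau(\cdot,q)$ are the Minkowski separations from the tips, and they determine $T$ and $|w|$. The components of $\{w\ne0\}$ correspond to the sides of the axis. So after a reflection $f_1$ and $f_2$ project to the same map into the plane. They are then equal or differ by the reflection in that plane.
\end{pr}

\section{Realization}\label{sec-real}

\subsection{Polyhedral spindles}

By Theorem \ref{thm-convex} and Propositions \ref{pop-model} and \ref{pop-bv}(i), the surface of a polyhedral convex spindle is a model whose measure is a finite sum $\sum_km_k\delta_{x_k}$. The $x_k$ are the vertices other than the tips. For any model with such a measure, we can reparametrize $u$ and $v$ so that
\begin{equation}\label{eq-poly}
\vp(u,v)=b+\ell t-\sum_km_k\,\#\{\text{lifts of $x_k$ that are}\le(u,v)\},
\end{equation}
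with $b\in\R$ and $\ell=\ell_-$. Indeed, $\vp$ equals some $F(u)+G(v)$ minus the sum in \eqref{eq-poly}, and we take $\ell^{-1}\log\int_{-\infty}^ue^F$ as the new $u$, and likewise for $v$. Near $p$ the metric is a flat cone of hyperbolic angle $\ell$, so these coordinates are unique up to translations and the exchange of $u$ and $v$. For a polyhedron, $\ell_-$ and $\ell_+$ are the perimeters of the links of the tips in the hyperbolic plane.

\begin{lem}[Compactness]\label{lem-cpt}
Let models $\vp_j$ of bounded total curvature converge to a model $\vp$. Let $f_j\colon X_{\vp_j}\to S_{K_j}$ be isometries onto the surfaces of polyhedral convex spindles. Then, along a subsequence, $K_j$ converges to a convex spindle $K$, and $f_j$ converges locally uniformly on $\mathcal Z$ to an isometry $f\colon X_\vp\to S_K$.
\end{lem}
\begin{pr}
The total curvature is $\ell_-+\ell_+$. The link of each tip contains the direction of the axis, so it lies within distance $\ell_\pm/2$ of that direction. Hence the $K_j$ have a common bound $\beta<1$. By Lemma \ref{lem-elem}(ii), $H_j\asymp\tau_{\vp_j}(p,q)\asymp1$. So a subsequence converges to a convex set $K$. The areas $\frac12\int e^{\vp_j}$ of the surfaces are bounded below, so $K$ is not a segment. Thus $K$ is a convex spindle.

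By Lemma \ref{lem-elem}(ii), $f_j$ and $f_j^{-1}$ preserve the property of staying away from the tips. Remark \ref{rem-lim} gives an isometry $\mathcal Z\to S_K^\circ$. It extends to the tips, since on both sides the time separations from the tips are suprema of those between other points.
\end{pr}

\begin{pop}[Realization of polyhedral spindles]\label{pop-poly}
Every model whose measure is a finite sum of atoms is isometric to the surface of a polyhedral convex spindle.
\end{pop}
\begin{pr}
Let $n$ be the number of atoms. Let $\mathcal M$ be the space of data in \eqref{eq-poly}, where
\[
b\in\R,\qquad m_k>0,\qquad0<\ell<\sum_k m_k,
\]
and $x_1=0,x_2,\dots,x_n\in\mathcal Z$ are distinct. It is a connected manifold of dimension $3n$. Convergence in $\mathcal M$ implies convergence of the models.

Let $\mathcal K$ be the space of polyhedral convex spindles, planar ones included, with $n$ labeled vertices besides the tips. We normalize the first vertex to lie in a fixed half-plane bounded by the axis. Then $\mathcal K$ is a non-empty open subset of $\R^{3n}$. Orient the surfaces by their outer normals. The normal form \eqref{eq-poly} defines a map $\Pi\colon\mathcal K\to\mathcal M$.

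\emph{$\Pi$ is injective.} If $\Pi(K)=\Pi(K')$, there is an isometry of the surfaces that preserves labels and orientation. By Theorem \ref{thm-rig} it is induced by the identity or by the reflection in the plane through the axis and the first vertex. The reflection reverses the orientation. So it is the identity, and $K=K'$.

\emph{$\Pi$ is continuous.} Let $K_j\to K$ in $\mathcal K$. The parameters $\ell$ and $m_k$ converge, being the perimeter of a link and the areas of normal cones. Translate the coordinates for the moment so that $b=0$. For a small fixed $\eps$ the part $\{T\le\eps\}$ of $K_j$ is a cone, and there $e^{\ell t}=\ell^2\tau(p,\cdot)^2$. So $t$ is bounded on $\{T=\eps\}$.

Follow a null line from this level up to a vertex. Whenever $t$ increases by one, the endpoints of that piece are also joined by a null line of the other family, and the two pieces form a non-contractible loop. By Lemma \ref{lem-elem}(iii) this uses up a definite amount of $T$. So the times $t(x_k)$ are bounded.

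After translating $x_1$ to $0$, all parameters therefore subconverge, and the models converge. By Lemma \ref{lem-cpt} the limit model is isometric to $S_K$, by a limit of isometries that preserve labels and orientation. So the limit of the parameters is $\Pi(K)$.

\emph{The image of $\Pi$ is closed.} Suppose $\Pi(K_j)$ converges in $\mathcal M$, and apply Lemma \ref{lem-cpt}. The limit $K$ is the convex hull of the tips and the points $f(x_k)$. These points are distinct atoms of the curvature measure, hence vertices. So $K\in\mathcal K$, and $\Pi(K)$ is the given limit.

By invariance of domain the image of $\Pi$ is also open. Hence $\Pi$ is surjective.
\end{pr}

\subsection{The general case}

\begin{thm}[Realization]\label{thm-real}
Every spindle, and more generally every model $X_\vp$, is isometric to the surface of a convex spindle in $\R^3_1$.
\end{thm}
\begin{pr}
By Proposition \ref{pop-model} it suffices to treat a model $\vp$ as in \eqref{eq-model}. Divide $\mathcal Z$ into cells by the null lines $u,v\in\frac1j\Z$, and divide these further into their parts in $\{t\le0\}$ and $\{t>0\}$. Move the mass of each cell to one of its points, and discard the cells beyond $|t|=j$. This gives a finite sum of atoms $\omega_j$. Define $\vp_j$ by \eqref{eq-model}, with $\omega_j$ and the same $F,G$.

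For $|t|\le R$, the difference $|\vp_j-\vp|$ at $(u,v)$ is at most the mass of two strips of width $2/j$ and bounded length around the null lines through $(u,v)$. The set of $u$ or $v$ for which such a strip has mass above $j^{-1/2}$ has measure $O(j^{-1/2})$. The concave profiles of the $\vp_j$ converge locally uniformly, so $\vp_j\le C-c|t|$ for large $j$. Thus the $\vp_j$ are models converging to $\vp$. Now apply Proposition \ref{pop-poly} and Lemma \ref{lem-cpt}.
\end{pr}

\begin{thm}[Local characterization]\label{thm-local}
A Lorentzian surface has non-negative timelike curvature if and only if it is locally isometric to a convex timelike surface in $\R^3_1$.
\end{thm}
\begin{pr}
One implication is contained in Theorem \ref{thm-convex}. For the other, use Theorem \ref{thm-conf} and rescale. A neighborhood of a given point becomes the square $Q=(0,\frac14)^2$, with $\vp$ as in \eqref{eq-phi}, where $u_0=v_0=0$, the functions $F,G$ are bounded and $\omega$ is finite.

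Extend $F$ and $G$ to $\R$ with $\kappa=1$, and add to $\omega$ three distinct atoms of mass one on the circle $\{t=1\}$ of $\mathcal Z$. Then \eqref{eq-model} defines a model that agrees with $\vp$ on $Q$, and $Q$ is causally convex in $\mathcal Z$. By Theorem \ref{thm-real} this model is the surface of a convex spindle $K$.

If $K$ were planar, its curvature would be carried by the two timelike curves of the rim. But the three added atoms are pairwise not causally related. So $\dim K=3$, and $Q$ is isometric to an open part of $\partial K\setminus\{p,q\}$.
\end{pr}

\section*{Conclusion}
\addcontentsline{toc}{section}{Conclusion}

In dimension two, non-negative timelike curvature has three equivalent local descriptions: by triangle comparison, by a conformal factor whose mixed derivative is a non-positive measure, and by convexity in Minkowski space. Spindles correspond bijectively to convex spindles. In particular, every such surface is locally a limit of smooth ones and of polyhedral ones with the same curvature bound, and every symmetry of a spindle extends to the body. From the point of view of $2+1$ gravity, each spindle is the timelike boundary of exactly one convex region of Minkowski space, possibly a planar one.
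\medskip

Several questions are not addressed here. We have treated only the curvature bound zero, and we expect analogous theorems for convex timelike surfaces in de Sitter and anti-de Sitter space. We have not shown that the realization of a smooth metric of positive curvature is smooth. Finally, it would be interesting to allow infinite total curvature, where the tangent cones at the tips should touch the light cone.

\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{AGKS23}

\bibitem[AFP00]{AFP00} L.~Ambrosio, N.~Fusco, and D.~Pallara. {\em Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem[AGKS23]{AGKS23} S.~B. Alexander, M.~Graf, M.~Kunzinger, and C.~S\"amann. Generalized cones as Lorentzian length spaces: Causality, curvature, and singularity theorems. {\em Comm. Anal. Geom.}, 31, 2023.

\bibitem[Ale48]{Ale48} A.~D. Alexandrov. {\em Intrinsic geometry of convex surfaces}. Moscow, 1948. English translation: Chapman \& Hall/CRC, 2006.

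\bibitem[Ale05]{Ale05} A.~D. Alexandrov. {\em Convex polyhedra}. Springer, 2005.

\bibitem[BHNR]{BHNR} T.~Beran, J.~Harvey, L.~Napper, and F.~Rott. A Toponogov globalisation result for Lorentzian length spaces. arXiv:2309.12733.

\bibitem[BHS26]{BHS26} T.~Beran, J.~Harvey, and C.~S\"amann. Curvature bounds, regularity and inextendibility of spacetimes. arXiv:2603.20802.

\bibitem[BKOR]{BKOR} T.~Beran, M.~Kunzinger, A.~Ohanyan, and F.~Rott. The equivalence of smooth and synthetic notions of timelike sectional curvature bounds. arXiv:2403.18077.

\bibitem[BKR24]{BKR24} T.~Beran, M.~Kunzinger, and F.~Rott. On curvature bounds in Lorentzian length spaces. {\em J. Lond. Math. Soc.}, 110, 2024. arXiv:2309.12062.

\bibitem[BMS22]{BMS22} W.~Barrera, L.~Montes de Oca, and D.~A. Solis. Comparison theorems for Lorentzian length spaces with lower timelike curvature bounds. {\em Gen. Relativity Gravitation}, 54(9), 2022.

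\bibitem[BORS23]{BORS23} T.~Beran, A.~Ohanyan, F.~Rott, and D.~A. Solis. The splitting theorem for globally hyperbolic Lorentzian length spaces with non-negative timelike curvature. {\em Lett. Math. Phys.}, 113, 2023.

\bibitem[BS23]{BS23} T.~Beran and C.~S\"amann. Hyperbolic angles in Lorentzian length spaces and timelike curvature bounds. {\em J. Lond. Math. Soc.}, 107, 2023. arXiv:2204.09491.

\bibitem[Fig17]{Fig17} A.~Figalli. {\em The Monge--Amp\`ere equation and its applications}. European Mathematical Society, 2017.

\bibitem[Fil07]{Fil07} F.~Fillastre. Fuchsian polyhedra in Lorentzian space-forms. arXiv:math/0702532.

\bibitem[FS17]{FS17} F.~Fillastre and D.~Slutskiy. Embeddings of non-positively curved compact surfaces in flat Lorentzian manifolds. arXiv:1703.07253.

\bibitem[Har82]{Har82} S.~G. Harris. A triangle comparison theorem for Lorentz manifolds. {\em Indiana Univ. Math. J.}, 31(3):289--308, 1982.

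\bibitem[Iwa01]{Iwa01} T.~Iwaniec. On the concept of the weak Jacobian and Hessian. In {\em Papers on analysis}, Rep. Univ. Jyv\"askyl\"a 83, 2001.

\bibitem[Ket26]{Ket26} C.~Ketterer. Convergence of Lorentzian spaces and curvature bounds for generalized cones. arXiv:2605.11271.

\bibitem[KS18]{KS18} M.~Kunzinger and C.~S\"amann. Lorentzian length spaces. {\em Ann. Global Anal. Geom.}, 54(3):399--447, 2018.

\bibitem[MS24]{MS24} E.~Minguzzi and S.~Suhr. Lorentzian metric spaces and their Gromov--Hausdorff convergence. {\em Lett. Math. Phys.}, 114, 2024.

\bibitem[Pog73]{Pog73} A.~V. Pogorelov. {\em Extrinsic geometry of convex surfaces}. American Mathematical Society, 1973.

\bibitem[Pro25]{Pro25} R.~Prosanov. Polyhedral surfaces in anti-de Sitter (2+1)-spacetimes. arXiv:2510.09313.

\bibitem[Res93]{Res93} Yu.~G. Reshetnyak. Two-dimensional manifolds of bounded curvature. In {\em Geometry IV}, Encyclopaedia Math. Sci. 70. Springer, 1993.

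\bibitem[Sch01]{Sch01} J.-M. Schlenker. Convex polyhedra in Lorentzian space-forms. {\em Asian J. Math.}, 5(2):327--363, 2001.

\bibitem[Sch14]{Sch14} R.~Schneider. {\em Convex bodies: the Brunn--Minkowski theory}. Second edition, Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
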